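\documentclass[10pt]{amsart}
\usepackage{amssymb,geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lm}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator*{\osc}{osc}

\title[Singular orthotropic diffusion]{H\"older continuity of the gradient for\\ a singular orthotropic diffusion equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
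\subjclass[2020]{35K67, 35B65, 35K92, 35B53}
\keywords{Singular parabolic equations, orthotropic $p$-Laplacian, gradient regularity, Liouville theorems.}

\begin{document}

\begin{abstract}
For $2-2/N<p<2$, we show that local weak solutions of the orthotropic $p$-Laplace diffusion equation in $\R^N$ have a H\"older continuous spatial gradient. For $N\ge 3$, this is new even for stationary solutions. The result extends to Lipschitz solutions of the equation with a different exponent in each direction.
\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{10cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Aim of the paper}
Take $N\ge2$, an open set $\Omega\subset\R^N$ and an open interval $I\subset\R$. This paper is about the continuity of the spatial gradient $\nabla u$ of solutions to
\begin{equation}\label{eqp}
u_t=\sum_{i=1}^N\left(|u_{x_i}|^{p-2}\,u_{x_i}\right)_{x_i},\qquad\mbox{in } I\times\Omega.
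\end{equation}
For the isotropic equation $u_t=\Delta_pu$ with $p>2N/(N+2)$, the gradient is bounded and H\"older continuous, by the work of DiBenedetto and Friedman \cite{DF,Dib}. Their method uses that the equation is uniformly parabolic wherever $|\nabla u|$ is of order one. This fails for \eqref{eqp}: the coefficient $|u_{x_i}|^{p-2}$ vanishes or blows up as soon as {\it a single component} of the gradient is zero.

The boundedness of $\nabla u$ is nevertheless known. For $p>2$, it is due to Bousquet, Brasco, Leone and Verde, see \cite{BBLV1} for stationary solutions and \cite{BBLV2} for the evolution. For $2N/(N+2)<p<2$, it follows from a theorem of Pisante and Verde \cite{PV}.

Continuity is a harder matter, already in the stationary case. In the plane, it was proved by Bousquet and Brasco \cite{BB} for every $p>1$. H\"older estimates in the plane have been obtained in \cite{MX} and, with the optimal exponent, in \cite{Ka}. The case $N\ge3$ was raised as an open problem in \cite[Remark 1.3]{BBLV1}, \cite[Remark 1.2]{BBL} and \cite[Section 7]{Mo2}. For stationary solutions and $p\ge2$, it has just been solved by Guan, Liang, Wang and Zhou \cite{GLWZ} and by Lee, Ok and Stroffolini \cite{LOS}. Both proofs rest on Caccioppoli inequalities which require the coefficients $|u_{x_i}|^{p-2}$ to be {\it bounded}. When $p<2$, these coefficients are unbounded and need not even be locally integrable. As far as we know, no continuity result for $\nabla u$ is available in the literature for $p<2$ and $N\ge3$.

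Our purpose is to treat this singular case, for the parabolic equation, in every dimension and in an explicit range of exponents.

\subsection{Main result}

\begin{main}
Let $N\ge 2$ and
\begin{equation}\label{range}
2-\frac{2}{N}<p<2.
\end{equation}
If $u\in L^p_{\rm loc}(I;W^{1,p}_{\rm loc}(\Omega))\cap C(I;L^2_{\rm loc}(\Omega))$ is a local weak solution of \eqref{eqp}, then $\nabla u$ is locally H\"older continuous in $I\times\Omega$, with an exponent depending only on $N$ and $p$. In particular, orthotropic $p$-harmonic functions are of class $C^{1,\alpha}_{\rm loc}$ in the range \eqref{range}.
\end{main}

The proof allows for a different exponent in each direction. Given $\bp=(p_1,\dots,p_N)\in(1,2]^N$, we consider
\begin{equation}\label{eq}
u_t=\sum_{i=1}^N\left(|u_{x_i}|^{p_i-2}\,u_{x_i}\right)_{x_i},
\end{equation}
under the assumption
\begin{equation}\label{H}
\sum_{i\ne j}\gamma_i<1\quad\mbox{for every } j=1,\dots,N,\qquad\mbox{where }\ \gamma_i:=\frac{2}{p_i}-1\in[0,1).
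\end{equation}
When all the exponents are equal to $p<2$, this is exactly \eqref{range}. For $M,R>0$, we set
\[
\cQ^M_R(t_0,x_0)=(t_0-R^2,t_0)\times\prod_{i=1}^N\big(x_{0,i}-M^{-\gamma_i}R,\ x_{0,i}+M^{-\gamma_i}R\big).
\]

\begin{teo}\label{teo:holder}
Assume \eqref{H}. There exist $\alpha\in(0,1)$ and $C>0$, depending only on $N$ and $\bp$, with the following property. If $u$ solves \eqref{eq} in $\cQ^M_R(t_0,x_0)$ and $|u_{x_i}|\le M^{2/p_i}$ there for every $i$, then
\begin{equation}\label{holder}
\osc_{\cQ^M_{\sigma R}(t_0,x_0)}u_{x_i}\le C\,M^{\frac2{p_i}}\,\sigma^\alpha,\qquad\mbox{for every } 0<\sigma<1,\ i=1,\dots,N.
\end{equation}
\end{teo}

The heart of the paper is the next statement.

\begin{teo}[Liouville theorem]\label{teo:liouville}
Assume \eqref{H}. If $u$ solves \eqref{eq} in $(-\infty,0)\times\R^N$ and $\nabla u$ is bounded, then $u$ is an affine function of $x$, independent of $t$.
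\end{teo}

\begin{rem}[Minimizers]
By \cite{BBL}, for $\bp\in(1,2]^N$ the bounded local minimizers of $\sum_i\int|u_{x_i}|^{p_i}/p_i\,dx$ are locally Lipschitz. Under \eqref{H}, Theorem \ref{teo:holder} shows that they are $C^{1,\alpha}_{\rm loc}$. For these exponents, this answers the questions of \cite{BBL,Mo2} recalled above.
\end{rem}

\begin{rem}[The range of exponents]
For $N=2$, condition \eqref{H} always holds. For every $N$, the range \eqref{range} strictly contains $2N/(N+1)<p<2$, the range of the Harnack inequality for singular diffusion (see \cite[Chapter VII]{Dib}). Indeed, $2-2/N$ is the Harnack threshold in $N-1$ variables.

The following example shows why this number appears. If one zooms on a stationary solution of \eqref{eqp} whose gradient is close to $(1,0,\dots,0)$, one formally gets
\[
w_{x_1x_1}+\sum_{i=2}^N\left(|w_{x_i}|^{p-2}\,w_{x_i}\right)_{x_i}=0.
\]
Away from the $x_1$-axis, this equation has a solution of the form
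\[
w=c\,(x_1)_+^{\frac{2}{2-p}}\,\|(x_2,\dots,x_N)\|_{\ell^{p'}}^{-\frac{p}{2-p}},\qquad c>0,
\]
if and only if $p<2-2/N$. Its derivative $w_{x_1}\ge0$ vanishes on a half-space. We do not claim that \eqref{range} is necessary for the continuity of $\nabla u$: the case $1<p\le 2-2/N$ is not covered here.
\end{rem}

\subsection{Technical aspects of the proof}
Theorem \ref{teo:holder} follows from Theorem \ref{teo:liouville} by compactness and by an intrinsic scaling which treats each coordinate separately. Scalings of this kind are also used in \cite{GLWZ,LOS}. In turn, Theorem \ref{teo:liouville} can be reduced to the stationary case.

Let then $u$ be a stationary solution on $\R^N$ with bounded gradient, and let $\cR$ be the essential range of $\nabla u$. We want to show that $\cR$ is a point. The idea of cutting pieces off $\cR$ by means of subsolutions $\Phi(\nabla u)$ is classical, see \cite{DS,CF}, and \cite{Mo1} for non-convex $\Phi$. It normally relies on a weak Harnack inequality for the linearized equation, which is not at our disposal. We replace it by a counting argument, with three ingredients.

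The first one is an estimate for the {\it caps} $\{\Phi>\max\Phi-\delta\}$ of $\cR$. Suppose that on such a cap the small components of the gradient, say those with $i\in S$, satisfy $|u_{x_i}|^{p_i/2}\le\delta/\theta$. Then $\nabla u$ lies in the cap on a fraction at least
\[
c\,\theta^{\gamma_S},\qquad \gamma_S=\sum_{i\in S}\gamma_i,
\]
of every large box of a suitable shape. Here $c$ does not depend on $\delta$. We get rid of the unbounded coefficients by an integration by parts, as is customary for the singular $p$-Laplacian \cite{Dib}. To obtain the exponent $\gamma_S$, we apply it only to the part of the flux which comes from $|u_{x_i}|^{p_i/2}\le\delta$.

The second ingredient is a weighted Kato inequality, a relative of the Stein--Weiss theorem \cite{SW} on the subharmonicity of $|\nabla u|^\beta$ for harmonic $u$ and some $\beta<1$. If $\gamma_S<1$, it provides a distance $d$ adapted to the equation, such that $d(\nabla u,y)^\beta$ is a subsolution for some $\beta<1$.

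The third ingredient is convex geometry. We tilt $\Phi$ by a random linear function. The probability that a given point belongs to the resulting cap, and that this cap has parameter about $\theta$, is $O(\theta)$. Since $\gamma_S<1$, a comparison with the lower bound $\theta^{\gamma_S}$ shows that some cap has $\theta$ of order one, that is, $\cR$ has a corner. Near a corner, the function $d^\beta$ creates as many disjoint caps as we wish, and each of them takes a fixed fraction of the same box. This is absurd.

\subsection{Plan of the paper}
Section \ref{sec:2} contains the notation and two auxiliary lemmas. The energy estimates, including the one for caps, are in Section \ref{sec:3}. We prove Theorem \ref{teo:liouville} in Section \ref{sec:4}, and we deduce Theorem \ref{teo:holder} and the Main Theorem in Section \ref{sec:5}.

\section{Preliminaries}\label{sec:2}

\subsection{Local solutions}
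We write $Q_R=(-R^2,0)\times(-R,R)^N$. Suprema and oscillations of measurable functions are essential ones. We set
\[
G_i(s)=\frac{|s|^{p_i}}{p_i},\qquad g_i(s)=|s|^{p_i-2}\,s,\qquad a_i(s)=(p_i-1)\,|s|^{p_i-2}.
\]
Thus $a_i\equiv1$ if $p_i=2$, and $a_i(0)=+\infty$ otherwise. We agree that $0\cdot\infty=0$. For $m>0$, we use the truncations
\[
a_i^m=\min\{a_i,m\},\qquad g_i^m(s)=\int_0^sa_i^m(\tau)\,d\tau.
\]
It will be useful to consider the more general equation
\begin{equation}\label{eqf}
u_t=\sum_{i=1}^N\big(f_i(u_{x_i})\big)_{x_i},
\end{equation}
where the $f_i$ are continuous on $[-1,1]$ and, for some $\nu\in(0,1]$,
\begin{equation}\label{struct}
|f_i|\le\frac1\nu,\qquad f_i(s)-f_i(s')\ge\nu\,(s-s')\quad\mbox{for } -1\le s'\le s\le1.
\end{equation}
Equations are understood in the sense of distributions. A solution is {\it normalized} if $|u_{x_i}|\le1$ for every $i$. The choice $f_i=g_i$ satisfies \eqref{struct} with $\nu=\min_ip_i-1$. Moreover, \eqref{eq} is invariant under translations and under
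\begin{equation}\label{scaling}
u\mapsto\frac{1}{M\,R}\,u\big(R^2\,t,\,M^{-\gamma_1}R\,x_1,\dots,M^{-\gamma_N}R\,x_N\big),
\end{equation}
which multiplies $u_{x_i}$ by $M^{-2/p_i}$. Hence every solution of \eqref{eq} with bounded gradient can be normalized.

If $u$ is a normalized solution of \eqref{eqf} in $Q_R$, its spatial mollification $u_r$ at scale $r\le R/2$ satisfies $|u-u_r|\le Cr$ and $|(u_r)_t|\le C/r$ in $Q_{R/2}$. With $r=|t-t'|^{1/2}$, we see that $u$ has a continuous representative such that
\begin{equation}\label{half}
|u(t,x)-u(t',x)|\le C(N,\nu)\,|t-t'|^\frac12\qquad\mbox{in } Q_{R/2}.
\end{equation}

\subsection{A De Giorgi lemma}
We need to know how the critical measure in De Giorgi's iteration depends on the ellipticity in each direction.

\begin{lm}\label{lm:DG}
Let $A\ge1$ and $\kappa_1,\dots,\kappa_N\in(0,1]$. Let $F$ be a function on $Q_1$, weakly differentiable in $x$, such that
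\[
\sup_{-\sigma^2<t<0}\int_{(-\sigma,\sigma)^N}(F-\ell)_+^2\,dx+\sum_{i=1}^N\kappa_i^2\iint_{Q_\sigma\cap\{F>\ell\}}F_{x_i}^2\,dt\,dx\le\frac{A}{(\sigma'-\sigma)^2}\,\big|Q_{\sigma'}\cap\{F>\ell\}\big|,
\]
whenever $0\le\ell\le1/2\le\sigma<\sigma'\le1$. There exists $c=c(N,A)>0$ such that
\[
|Q_1\cap\{F>0\}|\le c\,\prod_{i=1}^N\kappa_i\qquad\Longrightarrow\qquad F\le\frac12\ \mbox{ a.e. in } Q_{1/2}.
\]
\end{lm}
\begin{proof}
For $\varphi$ compactly supported in $x$, we have
\begin{equation}\label{sob}
\iint|\varphi|^{2+\frac4N}\,dt\,dx\le C_N\left(\sup_t\int\varphi^2\,dx\right)^\frac2N\prod_{i=1}^N\left(\iint\varphi_{x_i}^2\,dt\,dx\right)^\frac1N.
\end{equation}
This is the usual parabolic Sobolev inequality, applied to $\varphi(t,\lambda_1x_1,\dots,\lambda_Nx_N)$ and optimized under the constraint $\prod_i\lambda_i=1$.

Set $\sigma_j=(1+2^{-j})/2$, $\ell_j=(1-2^{-j})/2$, $\widetilde\sigma_j=(\sigma_j+\sigma_{j+1})/2$ and $Y_j=|Q_{\sigma_j}\cap\{F>\ell_j\}|$. Let $\eta$ be a spatial cut-off function between the cubes of half-sides $\sigma_{j+1}$ and $\widetilde\sigma_j$. On $Q_{\widetilde\sigma_j}$, the function $\varphi=(F-\ell_j)_+\,\eta$ satisfies
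\[
\sup_t\int\varphi^2\,dx\le C\,4^j\,Y_j,\qquad\iint\varphi_{x_i}^2\,dt\,dx\le C\,16^j\,\kappa_i^{-2}\,Y_j.
\]
Since $\varphi\ge2^{-j-2}$ on $Q_{\sigma_{j+1}}\cap\{F>\ell_{j+1}\}$, inequality \eqref{sob} gives
\[
Y_{j+1}\le C^{j+1}\Big(\prod_i\kappa_i\Big)^{-\frac2N}\,Y_j^{1+\frac2N},\qquad C=C(N,A)>1.
\]
By \cite[Chapter I, Lemma 4.1]{Dib}, $Y_j\to0$ provided that $Y_0\le c\prod_i\kappa_i$.
\end{proof}

\subsection{A weighted Kato inequality}
We denote by $\mathcal S_0$ the space of symmetric $N\times N$ matrices with zero trace, by $|B|$ the Euclidean norm of a matrix, and by $\mathbf e_1,\dots,\mathbf e_N$ the canonical basis.

\begin{lm}\label{lm:kato}
Let $\mu_1,\dots,\mu_N>0$ be such that $\sum_i\mu_i\le1$. For every $B\in\mathcal S_0$ and $\xi\in\R^N$,
\[
|B\,\xi|^2\le\left(\sum_{i=1}^N\frac{|B\,\mathbf e_i|^2}{\mu_i}\right)\left(\sum_{i=1}^N\mu_i\,(1-\mu_i)\,\xi_i^2\right).
\]
\end{lm}
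\begin{proof}
Take a unit vector $n$ such that $|B\xi|=\langle B\xi,n\rangle$. Set $y_i=\mu_i\,\xi_i$ and
\[
Y_i=y_i\,n-n_i\,y+\langle n,y\rangle\,\mathbf e_i\in\R^N.
\]
Since $B$ is symmetric and has zero trace, $\sum_i\langle B\mathbf e_i,Y_i\rangle=0$. Hence
\[
|B\xi|^2=\Big(\sum_i\langle B\mathbf e_i,\xi_i\,n-Y_i\rangle\Big)^2\le\Big(\sum_i\frac{|B\mathbf e_i|^2}{\mu_i}\Big)\Big(\sum_i\mu_i\,|\xi_i\,n-Y_i|^2\Big).
\]
We have $\langle n,Y_i\rangle=y_i$ and, by Lagrange's identity,
\[
|Y_i|^2=\sum_k(y_i\,n_k-n_i\,y_k)^2+\langle n,y\rangle^2\le|y|^2.
\]
Therefore $\sum_i\mu_i|\xi_i\,n-Y_i|^2\le\sum_i\mu_i\,\xi_i^2-2\,|y|^2+|y|^2=\sum_i\mu_i\,(1-\mu_i)\,\xi_i^2$.
\end{proof}

\section{Energy estimates}\label{sec:3}

\subsection{Estimates for a single derivative}

\begin{lm}[Caccioppoli inequality]\label{lm:cacc}
Let $u$ be a normalized solution of \eqref{eqf} in $Q_R$. Then $D^2u\in L^2(Q_r)$ for every $r<R$, and
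\begin{equation}\label{W22}
\iint_{Q_{R/2}}|D^2u|^2\,dt\,dx\le C(N,\nu)\,R^N.
\end{equation}
Moreover, let $\underline a_i\ge0$ be continuous functions with $f_i(s)-f_i(s')\ge\int_{s'}^s\underline a_i$ for $s'\le s$. Let $\phi\ge0$ be a $C^2$ convex function, or $\phi(s)=(s-\ell)_+^2$. Let $\eta$ be smooth on $\overline{Q_R}$ and vanish near the parabolic boundary. Then, for every $k$ and almost every $\tau$,
\begin{equation}\label{cacc}
\begin{split}
\int_{\{t=\tau\}}\phi(u_{x_k})\,\eta^2\,dx&+\sum_i\iint_{\{t<\tau\}}\underline a_i(u_{x_i})\,\phi''(u_{x_k})\,u_{x_ix_k}^2\,\eta^2\,dt\,dx\\
&\le\iint_{\{t<\tau\}}\Big[\phi(u_{x_k})\,(\eta^2)_t+\sum_if_i(u_{x_i})\,\big(\phi'(u_{x_k})\,(\eta^2)_{x_i}\big)_{x_k}\Big]\,dt\,dx.
\end{split}
\end{equation}
\end{lm}
\begin{proof}
Let $\Delta_h$ be the difference quotient in the direction $\mathbf e_k$ and let $w=\Delta_hu$. Then $|w|\le1$ and $w_t=\sum_i(\Delta_h[f_i(u_{x_i})])_{x_i}$. For $\phi\in C^2$, we test this equation with $\phi'(w)\,\eta^2$, which is justified by Steklov averaging. We get
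\begin{equation}\label{cacch}
\begin{split}
\int_{\{t=\tau\}}\phi(w)\,\eta^2&+\sum_i\iint_{\{t<\tau\}}\Delta_h[f_i(u_{x_i})]\,w_{x_i}\,\phi''(w)\,\eta^2\\
&=\iint_{\{t<\tau\}}\Big[\phi(w)\,(\eta^2)_t+\sum_if_i(u_{x_i})\,\Delta_{-h}\big(\phi'(w)\,(\eta^2)_{x_i}\big)\Big].
\end{split}
\end{equation}
Choose first $\phi(s)=s^2$. The $L^1$ norm of a difference quotient is bounded by that of the derivative, thus \eqref{struct} gives
\[
\iint|\nabla w|^2\,\eta^2\le C\iint\Big(|(\eta^2)_t|+|D^2(\eta^2)|+|\nabla w|\,|\eta|\,|\nabla\eta|\Big).
\]
After absorbing the last term, we have a bound independent of $h$. This proves the first assertion and \eqref{W22}.

It follows that $w\to u_{x_k}$ and $\nabla w\to\nabla u_{x_k}$ in $L^2(Q_r)$, for $r<R$. Moreover, $\Delta_h[f_i(u_{x_i})]\,w_{x_i}\ge\underline a_{i,h}\,w_{x_i}^2$, where $\underline a_{i,h}$ is the mean value of $\underline a_i$ between $u_{x_i}(t,x)$ and $u_{x_i}(t,x+h\mathbf e_k)$. These functions are uniformly bounded and converge in measure to $\underline a_i(u_{x_i})$. We can then pass to the limit in \eqref{cacch} and obtain \eqref{cacc}. Finally, $(s-\ell)_+^2$ is approximated by $C^2$ convex functions whose second derivatives increase to $2\cdot1_{\{s>\ell\}}$.
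\end{proof}

\begin{lm}\label{lm:eps}
There exists $\varepsilon_0=\varepsilon_0(N,\nu)>0$ such that, for every normalized solution of \eqref{eqf} in $Q_2$, every $k$ and every $s\in[-1,1]$,
\[
\Big|Q_2\cap\Big\{|u_{x_k}-s|>\frac18\Big\}\Big|\le\varepsilon_0\qquad\Longrightarrow\qquad|u_{x_k}-s|\le\frac14\ \mbox{ a.e. in } Q_1.
\]
\end{lm}
\begin{proof}
We use \eqref{cacc} with $\underline a_i=\nu$, $\phi=(\,\cdot-\ell)_+^2$, $\ell\ge-1$ and $0\le\eta\le1$. The right-hand side is at most
\[
C\iint_{\{u_{x_k}>\ell,\ t<\tau\}}\Big(|\eta_t|+|\nabla\eta|^2+|D^2\eta|+|u_{x_kx_k}|\,\eta\,|\nabla\eta|\Big)\,dt\,dx,
\]
and the last term can be absorbed. Thus Lemma \ref{lm:DG} applies to $F(t,x)=4\,(u_{x_k}(4t,2x)-s-1/8)$, with $\kappa_i=1$. It gives $u_{x_k}\le s+1/4$ in $Q_1$. For the lower bound, we argue on $-u$.
\end{proof}

For solutions of \eqref{eq}, we introduce the symmetric matrix
\[
B_{ik}=\sqrt{a_i(u_{x_i})\,a_k(u_{x_k})}\ u_{x_ix_k}.
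\]
It is finite almost everywhere, since $\nabla u_{x_i}=0$ a.e. on $\{u_{x_i}=0\}$.

\begin{lm}\label{lm:B}
If $u$ is a normalized solution of \eqref{eq} in $Q_R$, then
\[
\iint_{Q_{R/2}}|B|^2\,dt\,dx\le C(N,\bp)\,R^N\qquad\mbox{and}\qquad u_t=\tr B\ \mbox{ in } Q_{R/2}.
\]
\end{lm}
\begin{proof}
We use \eqref{cacc} with $\underline a_i=a_i^m$, $\phi(s)=\int_0^sg_k^m$ and a standard cut-off function. This yields
\[
\sum_i\iint a_i^m(u_{x_i})\,a_k^m(u_{x_k})\,u_{x_ix_k}^2\,\eta^2\le C\,R^N+\frac CR\iint a_k^m(u_{x_k})\,|u_{x_kx_k}|\,\eta,
\]
with $C$ independent of $m$. The last integral is absorbed by the term $i=k$, and the estimate follows by monotone convergence. Consequently, $(g_i^m(u_{x_i}))_{x_i}=a_i^m(u_{x_i})\,u_{x_ix_i}$ converges to $B_{ii}$ in $L^2(Q_{R/2})$. Hence $(g_i(u_{x_i}))_{x_i}=B_{ii}$.
\end{proof}

\subsection{Admissible functions}
We set $G(z)=(G_1(z_1),\dots,G_N(z_N))$. We say that $\Phi$ is {\it regular} on a compact set $K\subset\R^N$ if $\Phi=\cF\circ G$ near $K$, for some $\cF\in C^\infty(\R^N)$. Such a function is $C^1$. Outside the coordinate hyperplanes, we define its intrinsic gradient and Hessian by
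\[
(\xi_\Phi)_i=\frac{\Phi_{z_i}}{\sqrt{a_i(z_i)}},\qquad(P_\Phi)_{ik}=\frac{\Phi_{z_iz_k}}{\sqrt{a_i(z_i)\,a_k(z_k)}}.
\]
Both extend continuously across these hyperplanes. Indeed, if $\cF_i$ and $\cF_{ik}$ are the derivatives of $\cF$ at $G(z)$,
\begin{equation}\label{xiP}
(\xi_\Phi)_i=\cF_i\,V_i,\qquad(P_\Phi)_{ik}=\cF_i\,\delta_{ik}+\cF_{ik}\,V_i\,V_k,\qquad\mbox{where }\ V_i=\frac{\mathrm{sign}(z_i)\,|z_i|^{p_i/2}}{\sqrt{p_i-1}}.
\end{equation}

\begin{defi}
A function $\Phi$ is {\it admissible} on $K$ if it is regular on $K$ and
\[
\tr\big(P_\Phi(z)\,B^2\big)>0,\qquad\mbox{for every } z\in K,\ B\in\mathcal S_0\setminus\{0\}.
\]
\end{defi}

In this case, by compactness there exists $M\ge1$ such that
\begin{equation}\label{M}
|\nabla\Phi|\le M,\qquad|P_\Phi|\le M,\qquad\tr(P_\Phi\,B^2)\ge\frac{|B|^2}{M}\qquad\mbox{on } K,\ \mbox{ for every } B\in\mathcal S_0.
\end{equation}
For example, $\sum_iG_i(z_i)$ is admissible, since its intrinsic Hessian is the identity. Admissible functions need not be convex.

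\subsection{The measure of a cap}\label{sub:cap}
In this subsection, $u=u(x)$ is a normalized stationary solution of \eqref{eq} on the whole $\R^N$. By Lemmas \ref{lm:cacc} and \ref{lm:B},
\[
u\in W^{2,2}_{\rm loc}(\R^N),\qquad B\in L^2_{\rm loc}(\R^N),\qquad B\in\mathcal S_0\ \mbox{ a.e.}
\]
We denote by $\cR\subset[-1,1]^N$ the essential range of $\nabla u$. This is the compact set of those $z$ such that $|\{\nabla u\in U\}|>0$ for every neighborhood $U$ of $z$.

We fix $S\subset\{1,\dots,N\}$ and write $\gamma_S=\sum_{i\in S}\gamma_i$. For $r>0$ and $0<\delta\le1$, we define the box
\[
\cP_{r,\delta}=\prod_{i=1}^N(-\rho_i,\rho_i),\qquad\rho_i=\begin{cases}r\,\delta^{-\gamma_i},&i\in S,\\ r,&i\notin S,\end{cases}
\]
and the probability measure
\[
\fm_{r,\delta}(U)=\frac{|\{x\in\cP_{r,\delta}\,:\,\nabla u(x)\in U\}|}{|\cP_{r,\delta}|}.
\]

\begin{lm}[Caps have positive density]\label{lm:cap}
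Let $K$ be a compact set which meets $\cR$, such that $|z_i|\ge b>0$ on $K$ for every $i\notin S$. Let $\Phi$ be admissible on $K$, satisfy \eqref{M}, and let $|\xi_\Phi|\le L$ on $K$. Set
\[
H=\max_{\cR\cap K}\Phi,\qquad\cC=\{z\in\cR\cap K\,:\,\Phi(z)>H-\delta\}.
\]
There exist $\delta_0=\delta_0(\bp,M)>0$ and $c=c(N,\bp,b,L)>0$ with the following property. Assume that $0<\delta\le\delta_0$, that $\Phi<H-\delta$ on $\cR\cap\partial K$ and that, for some $0<\theta\le1$,
\begin{equation}\label{width}
|z_i|^\frac{p_i}2\le\frac\delta\theta,\qquad\mbox{for every } z\in\cC,\ i\in S.
\end{equation}
Then
\[
\liminf_{r\to\infty}\fm_{r,\delta}(\cC)\ge c\,\theta^{\gamma_S}.
\]
\end{lm}
It is essential that $c$ depends neither on $\delta$ nor on $M$.
\begin{proof}
We choose $\delta_0$ so that $M^3\delta_0\le1$, and $M\delta_0^{\gamma_i}\le1$ whenever $\gamma_i>0$. For $H-\delta\le\ell\le H$, let
\[
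\psi=\psi_\ell=(\Phi(\nabla u)-\ell)_+\,1_K(\nabla u),\qquad E=\{\psi>0\}.
\]
Then $0\le\psi\le\delta$. The set $\cR\cap K\cap\{\Phi\ge H-\delta\}$ is a compact subset of the interior of $K$. Thus $1_K$ can be replaced by a smooth cut-off function equal to $1$ near this set, without changing $\psi$. It follows that $\psi\in W^{1,2}_{\rm loc}$ and
\begin{equation}\label{gradpsi}
\sqrt{a_i(u_{x_i})}\,\psi_{x_i}=1_E\,(B\,\xi)_i.
\end{equation}
Here and below, $\xi=\xi_\Phi(\nabla u)$ and $P=P_\Phi(\nabla u)$.
\vskip.2cm\noindent
{\bf Step 1: an identity.} For bounded vector fields $X,W\in W^{1,2}_{\rm loc}$ and $\varphi\in C^\infty_0(\R^N)$, we have
\begin{equation}\label{null}
\sum_{i,k}\int(X_i)_{x_k}\,(W_k)_{x_i}\,\varphi\,dx+\sum_{i,k}\int(X_i)_{x_k}\,W_k\,\varphi_{x_i}\,dx=\int\dive X\,\dive(W\varphi)\,dx.
\end{equation}
This follows from two integrations by parts if $X$ is smooth, and by density in general. We write $\Phi=\cF\circ G$ and take
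\[
X_i=g_i^m(u_{x_i}),\qquad W_k=\psi\,\cF_k(G(\nabla u))\,g_k^m(u_{x_k}).
\]
Then $(X_i)_{x_k}=a_i^m\,u_{x_ix_k}$ and, omitting the arguments,
\[
(W_k)_{x_i}=\psi_{x_i}\,\cF_k\,g_k^m+\psi\,g_k^m\sum_l\cF_{kl}\,g_l\,u_{x_lx_i}+\psi\,\cF_k\,a_k^m\,u_{x_kx_i}.
\]
We let $m\to\infty$. Clearly, $W\to\psi\,\nabla\Phi(\nabla u)$ uniformly. By \eqref{xiP} and \eqref{gradpsi}, almost everywhere
\[
\sum_{i,k}(X_i)_{x_k}(W_k)_{x_i}\to1_E\,|B\xi|^2+\psi\,\tr(PB^2),\qquad\dive W\to\mathcal D:=1_E\,\langle B\xi,\xi\rangle+\psi\,\tr(PB).
\]
Since $a_k^m\le a_k$ and $|g_k^m|\le|g_k|=|V_k|\sqrt{a_k}$, these two sequences are dominated by multiples of $|B|^2$ and $|B|$, respectively. Moreover, $\dive X\to\tr B=0$ in $L^2_{\rm loc}$. Thus the right-hand side of \eqref{null} tends to $0$.

In the second term of \eqref{null}, for $i\in S$ we set $m_i=\delta^{-2\gamma_i}$ and split
\[
X_i=g_i^{m_i}(u_{x_i})+(g_i^m-g_i^{m_i})(u_{x_i}).
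\]
We integrate by parts in $x_k$ the contribution of the second summand, before passing to the limit. For $i\notin S$, no splitting is needed, because $a_i(u_{x_i})$ is bounded on $E$. We obtain
\begin{equation}\label{identity}
\begin{split}
\int_E\Big(|B\xi|^2+\psi\,\tr(PB^2)\Big)\,\varphi\,dx&=-\sum_{i=1}^N\int_E\overline a_i\,\psi\,\psi_{x_i}\,\varphi_{x_i}\,dx\\
&\quad+\sum_{i\in S}\int_EZ_i\,\Big(\mathcal D\,\varphi_{x_i}+\psi\,\langle\nabla\Phi(\nabla u),\nabla\varphi_{x_i}\rangle\Big)\,dx.
\end{split}
\end{equation}
Here $\overline a_i=a_i(u_{x_i})$ for $i\notin S$, while $\overline a_i=a_i^{m_i}(u_{x_i})$ and $Z_i=(g_i-g_i^{m_i})(u_{x_i})$ for $i\in S$.
\vskip.2cm\noindent
{\bf Step 2: a Caccioppoli inequality.} In this step, $C=C(N,\bp,b,L)$. On $E$, we have
\begin{equation}\label{three}
\sqrt{\overline a_i}\le C\,\frac{\rho_i}{r},\qquad|Z_i|\le\delta\,\frac{\rho_i}{r},\qquad|\Phi_{z_i}(\nabla u)|\le C\,\frac{\rho_i}{r}.
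\end{equation}
The first bound is the definition of $m_i$ and $\rho_i$. For the second one, observe that $a_i(s)\le m_i$ for $|s|\ge\delta^{2/p_i}$. Hence $|g_i-g_i^{m_i}|\le g_i(\delta^{2/p_i})=\delta^{1-\gamma_i}$. The third one follows from $|\Phi_{z_i}|\le L\sqrt{a_i}$ if $i\notin S$ or $p_i=2$, and from $M\le\delta^{-\gamma_i}$ otherwise.

Let $1/2\le\sigma<\sigma'\le1$. We take $\varphi=\eta^2$, where $\eta$ is a cut-off function between $\sigma\cP_{r,\delta}$ and $\sigma'\cP_{r,\delta}$ such that
\[
|\eta_{x_i}|\le\frac{C}{(\sigma'-\sigma)\,\rho_i},\qquad|\eta_{x_ix_k}|\le\frac{C}{(\sigma'-\sigma)^2\,\rho_i\,\rho_k}.
\]
Set $\Gamma=\delta/(r\,(\sigma'-\sigma))$. We use \eqref{three} in \eqref{identity}, together with $\psi\le\delta$, $\sqrt{\overline a_i}\,|\psi_{x_i}|\le|B\xi|$ and $|\mathcal D|\le L\,|B\xi|+M\psi\,|B|$. This gives
\[
\int_E\Big(|B\xi|^2+\frac{\psi\,|B|^2}{M}\Big)\eta^2\,dx\le C\int_{E\cap\sigma'\cP_{r,\delta}}\Big(\Gamma\,\eta\,|B\xi|+\Gamma\,\eta\,M\,\psi\,|B|+\Gamma^2\Big)\,dx.
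\]
By Young's inequality, the first two terms on the right are absorbed, at the price of $C\,\Gamma^2(1+M^3\psi)\le2\,C\,\Gamma^2$. In view of \eqref{gradpsi}, we have proved
\begin{equation}\label{cacccap}
\sum_{i=1}^N\int_{\sigma\cP_{r,\delta}}a_i(u_{x_i})\,\psi_{x_i}^2\,dx\le\frac{C\,\delta^2}{r^2\,(\sigma'-\sigma)^2}\,|E\cap\sigma'\cP_{r,\delta}|.
\end{equation}
{\bf Step 3: conclusion.} Let $\kappa_i=\theta^{\gamma_i}$ for $i\in S$, and $\kappa_i=1$ otherwise. Since $a_i(s)=(p_i-1)\,(|s|^{p_i/2})^{-2\gamma_i}$, by \eqref{width} and $|u_{x_i}|\le1$ we have
\[
a_i(u_{x_i})\ge(p_i-1)\,\kappa_i^2\,\frac{\rho_i^2}{r^2}\qquad\mbox{on } E.
\]
Consider the time-independent function $F(t,x)=\delta^{-1}\,\psi_{H-\delta}(\rho_1x_1,\dots,\rho_Nx_N)$, which takes values in $[0,1]$. By \eqref{cacccap}, it satisfies the assumption of Lemma \ref{lm:DG} with $A=A(N,\bp,b,L)$. Moreover, $|Q_1\cap\{F>0\}|=2^N\,\fm_{r,\delta}(\cC)$.

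The set $\{\Phi>H-\delta/2\}\cap\mathrm{int}\,K$ is open and meets $\cR$. Thus, for every large $r$, we have $F>1/2$ on a subset of $Q_{1/2}$ of positive measure. By Lemma \ref{lm:DG}, this forces $2^N\fm_{r,\delta}(\cC)\ge c\prod_i\kappa_i=c\,\theta^{\gamma_S}$.
\end{proof}

\section{The Liouville theorem}\label{sec:4}

\subsection{Stationary solutions}

\begin{prop}\label{prop:stat}
Assume \eqref{H}. Every normalized stationary solution of \eqref{eq} on $\R^N$ is affine.
\end{prop}
\begin{proof}
We keep the notation of Subsection \ref{sub:cap} and suppose by contradiction that $\cR$ is not a point. Observe that $\cR$ is connected. Otherwise, there would be a smooth function $\chi$, locally constant near $\cR$ but not constant on $\cR$. Then $\chi(\nabla u)\in W^{1,2}_{\rm loc}(\R^N)$ would be a non-constant function with zero gradient.
\vskip.2cm\noindent
{\bf Step 1: the choice of a contact point.} We call $z\in\cR$ a {\it contact point} if it is a local maximum point of $\Phi|_{\cR}$, for some $\Phi$ which is admissible on a closed ball centered at $z$. Any maximum point of $\sum_iG_i(z_i)$ on $\cR$ is a contact point different from the origin.

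We choose a contact point $z^0$ having {\it the least possible number of zero coordinates}, and a corresponding function $\Phi_0$. We set
\[
S=\{i\,:\,z^0_i=0\},\qquad\Pi=\{z\in\R^N\,:\,z_i=0\ \mbox{ for every } i\in S\}.
\]
The set $S$ is a proper, possibly empty, subset of $\{1,\dots,N\}$. Hence $\dim\Pi\ge1$ and, by \eqref{H},
\begin{equation}\label{gammaS}
\gamma_S<1.
\end{equation}
Let $K_0$ be a small closed ball centered at $z^0$, such that $\Phi_0$ is admissible on $K_0$, $\Phi_0\le\Phi_0(z^0)$ on $\cR\cap K_0$, and $|z_i|\ge b>0$ on $K_0$ for $i\notin S$. By the minimality of $z^0$,
\begin{equation}\label{minimal}
\mbox{every contact point lying in $K_0$ belongs to $\Pi$.}
\end{equation}
For $i\notin S$, the coordinate $z_i$ is a smooth function of $G_i(z_i)$ near $K_0$. Thus, for $e\in\Pi$, the function $\langle e,z\rangle$ is regular on $K_0$, with zero intrinsic Hessian. From now on, constants may depend on $N,\bp,S$ and $K_0$ without further notice.
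\vskip.2cm\noindent
{\bf Step 2: an adapted distance.} By \eqref{gammaS}, we can fix $\mu_i>\gamma_i$ for $i\in S$, with $\sum_{i\in S}\mu_i<1$. For $i\notin S$, we set $\mu_i=\mu_i(z)=\varepsilon\,a_i(z_i)$, where $\varepsilon>0$ is so small that $\sum_{i=1}^N\mu_i\le1$ on $K_0$. For $y\in\Pi$, we define
\[
d(z,y)=\left(\sum_{i\notin S}(z_i-y_i)^2+2\,\varepsilon\sum_{i\in S}\frac{G_i(z_i)}{\mu_i}\right)^\frac12.
\]
Note that $d(z,y)=|z-y|$ for $z\in\Pi$, and that $d(z,y)\le d(z,y')+|y-y'|$ for $y'\in\Pi$. The powers of $d=d(\cdot,y)$ are regular on the compact subsets of $K_0\setminus\{y\}$. We claim that there exist $\beta\in(0,1)$ and $C>0$, independent of $y$, such that for $\beta\le s\le1$
\begin{equation}\label{dsub}
\tr(P_{d^s}\,B^2)\ge0\quad\mbox{for every } B\in\mathcal S_0,\qquad|\xi_{d^s}|\le C\,d^{s-1},\qquad\mbox{on } K_0\setminus\{y\}.
\end{equation}
Indeed, let $q=d^2/(2\varepsilon)$ and $\xi=\xi_q$. A direct computation gives
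\[
P_q=\mathrm{diag}\Big(\frac1{\mu_1},\dots,\frac1{\mu_N}\Big),\qquad2\,q=\sum_{i\notin S}\mu_i\,\xi_i^2+\sum_{i\in S}(1-\gamma_i)\,\mu_i\,\xi_i^2.
\]
The $\mu_i$ are bounded away from $0$ on $K_0$. Hence $|\xi|^2\le C\,q$, which is the second part of \eqref{dsub}. Since moreover $\mu_i>\gamma_i$ for $i\in S$, there exists $\kappa\in(1/2,1)$ such that $\sum_i\mu_i(1-\mu_i)\,\xi_i^2\le2\,\kappa\,q$. Then Lemma \ref{lm:kato} yields $|B\xi|^2\le2\,\kappa\,q\,\tr(P_qB^2)$, and thus
\[
\begin{split}
\tr\big(P_{q^{s/2}}B^2\big)&=\frac s2\,q^{\frac s2-1}\left(\tr(P_qB^2)-\frac{2-s}{2}\,\frac{|B\xi|^2}{q}\right)\\
&\ge\frac s2\,q^{\frac s2-1}\,\big(1-(2-s)\,\kappa\big)\,\tr(P_qB^2).
\end{split}
\]
The claim follows with $\beta=2-1/\kappa$.

As $P_q$ is bounded, we can subtract from $\Phi_0$ a small multiple of $d(\cdot,z^0)^2$ and keep it admissible. We may thus assume that $z^0$ is the only maximum point of $\Phi_0$ on $\cR\cap K_0$.
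\vskip.2cm\noindent
{\bf Step 3: tilting a peak.} Let $L\ge1$. An {\it $L$-peak} is a pair $(K,\Phi)$, where $K\subset K_0$ is a compact set which meets $\cR$ and $\Phi$ is admissible on $K$, such that for some $\lambda>0$ and $\overline y\in\Pi$
\begin{equation}\label{peak}
|\xi_\Phi|\le L\ \mbox{ and }\ d(\cdot,\overline y)\le L\,\lambda\ \mbox{ on } K,\qquad\Phi\le\max_{\cR\cap K}\Phi-\lambda\ \mbox{ on } \cR\cap\partial K.
\end{equation}
Its {\it top} is the set $T=\{z\in\cR\cap K:\Phi(z)\ge\max_{\cR\cap K}\Phi-\lambda/2\}$, a compact subset of the interior of $K$.

We fix an $L$-peak and set $\theta_0=1/(8L)$. For $e\in\Pi$, we define
\[
\Phi_e(z)=\Phi(z)+\langle e,z\rangle,\qquad H(e)=\max_{\cR\cap K}\Phi_e,\qquad v_e=H(e)-\Phi_e.
\]
The function $H$ is convex on $\Pi$, and $v_e\ge0$ on $\cR\cap K$. If $|e|<\theta_0$, $0\le\theta\le\theta_0$ and $y\in K\cap\Pi$, then both $\langle e,\cdot\rangle$ and $\theta\,d(\cdot,y)$ have oscillation at most $\lambda/4$ on $K$. Hence
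\begin{equation}\label{interior}
\mbox{the maximum points of $\Phi_e$ and of $\Phi_e+\theta\,d(\cdot,y)$ on $\cR\cap K$ belong to $T$.}
\end{equation}
Let $\mathcal E$ be the set of those $e\in\Pi$ with $|e|<\theta_0$ at which $H$ is differentiable. It has full measure in this ball. For $e\in\mathcal E$, a maximum point of $\Phi_e$ on $\cR\cap K$ is a contact point, thus it lies in $\Pi$ by \eqref{minimal}. It is also a subgradient of $H$ at $e$, so it coincides with $y_e:=\nabla H(e)$. We set
\[
\Lambda(e,\theta)=\max_{e'\in\Pi,\ |e'|\le\theta}\Big(H(e+e')-H(e)-\langle e',y_e\rangle\Big),
\]
and we claim that
\begin{equation}\label{cone}
\theta\,d(z,y_e)\le v_e(z)+\Lambda(e,\theta),\qquad\mbox{for every } z\in\cR\cap K,\ 0<\theta\le\theta_0.
\end{equation}
Let $y$ be a maximum point of $\theta\,d(\cdot,y_e)-v_e$ on $\cR\cap K$. If $y=y_e$, the maximum is $0$ and we are done. Otherwise, this function is admissible near $y$, by \eqref{dsub} with $s=1$. By \eqref{interior}, $y$ is then a contact point, and so $y\in\Pi$. With $e'=\theta\,(y-y_e)/|y-y_e|\in\Pi$, we get
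\[
\theta\,d(y,y_e)-v_e(y)=\Phi_{e+e'}(y)-H(e)-\langle e',y_e\rangle\le\Lambda(e,\theta).
\]
This proves \eqref{cone}.
\vskip.2cm\noindent
{\bf Step 4: counting the caps.} We show that there exists $c(L)>0$ with the following property. For every $L$-peak $(K,\Phi)$ and every $\delta>0$ smaller than a threshold depending on the peak,
\begin{equation}\label{mass}
\liminf_{r\to\infty}\fm_{r,\delta}(K)\ge c(L),
\end{equation}
and there exists $e\in\mathcal E$ such that
\begin{equation}\label{corner}
c(L)\,d(z,y_e)\le v_e(z)+2\,\delta,\qquad\mbox{for every } z\in\cR\cap K.
\end{equation}
The function $\Lambda(e,\theta)$ is measurable in $e$, continuous and non-decreasing in $\theta$, and vanishes for $\theta=0$. Thus
\[
\theta(e)=\max\{\theta\in[0,\theta_0]\,:\,\Lambda(e,\theta)\le2\,\delta\}
\]
is a positive measurable function on $\mathcal E$. By \eqref{cone}, on the cap $\cC_e=\{z\in\cR\cap K:v_e(z)<\delta\}$ we have $d(z,y_e)\le3\,\delta/\theta(e)$. In particular, $|z_i|^{p_i/2}\le C\,\delta/\theta(e)$ on $\cC_e$, for $i\in S$.

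The functions $\Phi_e$, $e\in\mathcal E$, satisfy \eqref{M} with a common $M$, as well as $|\xi_{\Phi_e}|\le L+C$. Moreover, $v_e\ge3\lambda/4$ on $\cR\cap\partial K$. Hence, for $\delta\le\min\{\delta_0,\lambda/2\}$, Lemma \ref{lm:cap} gives
\begin{equation}\label{lower}
\liminf_{r\to\infty}\fm_{r,\delta}(\cC_e)\ge c'\,\theta(e)^{\gamma_S},\qquad\mbox{for every } e\in\mathcal E,
\end{equation}
with $c'=c'(L)>0$.

We now bound the overlap of these caps. For $z\in\cR\cap K$, the set
\[
O_z=\{e\in\Pi\,:\,|e|<\theta_0,\ v_e(z)<\delta\}
\]
is open in $\Pi$ and convex. Let $e\in O_z\cap\mathcal E$ be such that $\theta(e)<\theta_0$. Then $\Lambda(e,\theta(e))=2\delta$, so there exists $e'\in\Pi$ with $|e'|\le\theta(e)$ and
\[
H(e+e')-H(e)-\langle e',y_e\rangle=2\,\delta.
\]
By convexity, $H(e-e')-H(e)+\langle e',y_e\rangle\ge0$. Summing up, we find
\[
v_{e+e'}(z)+v_{e-e'}(z)\ge2\,v_e(z)+2\,\delta\ge2\,\delta.
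\]
Thus one of the points $e\pm e'$ is not in $O_z$, and $\mathrm{dist}(e,\Pi\setminus O_z)\le\theta(e)$.

Let $\mathbb P$ be the normalized Lebesgue measure on the ball $\{e\in\Pi:|e|<\theta_0\}$. The inner parallel sets of $O_z$ are convex subsets of this ball, so their perimeter does not exceed that of the ball. By the coarea formula,
\[
\mathbb P\big(\{e\in O_z\,:\,\mathrm{dist}(e,\Pi\setminus O_z)\le\theta\}\big)\le N\,\frac{\theta}{\theta_0}.
\]
Consequently, the sets $\mathcal E_j=\{e\in\mathcal E:2^{-j-1}\theta_0<\theta(e)\le2^{-j}\theta_0\}$ satisfy $\mathbb P(\mathcal E_j\cap O_z)\le N\,2^{-j}$ for $j\ge1$. By \eqref{lower}, Fatou's lemma and Fubini's theorem,
\[
\begin{split}
c'\,(2^{-j-1}\theta_0)^{\gamma_S}\,\mathbb P(\mathcal E_j)&\le\liminf_{r\to\infty}\int_{\mathcal E_j}\fm_{r,\delta}(\cC_e)\,d\mathbb P(e)\\
&=\liminf_{r\to\infty}\int_{\cR\cap K}\mathbb P(\mathcal E_j\cap O_z)\,d\fm_{r,\delta}(z)\le N\,2^{-j}.
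\end{split}
\]
Therefore $\mathbb P(\mathcal E_j)\le C(L)\,2^{-j(1-\gamma_S)}$. By \eqref{gammaS}, there exists $j_0=j_0(L)\ge1$ such that $\sum_{j\ge j_0}\mathbb P(\mathcal E_j)<1$. Hence $\theta(e)\ge2^{-j_0}\theta_0$ for some $e\in\mathcal E$. For this $e$, \eqref{lower} gives \eqref{mass} and \eqref{cone} gives \eqref{corner}.
\vskip.2cm\noindent
{\bf Step 5: many disjoint peaks.} By the end of Step 2, $(K_0,\Phi_0)$ is an $L_0$-peak for some $L_0$. Let $T_0$ be its top. The diameter of $\{d(\cdot,y)\le\varrho\}$ does not depend on $y$ and tends to $0$ with $\varrho$. Thus we can fix $\varrho>0$ such that, for every $y\in T_0\cap\Pi$, this set is contained in $K_0$ and does not contain $\cR$.

Let $\delta_1>0$ be small. We apply \eqref{corner} to $(K_0,\Phi_0)$ with $\delta=\delta_1$, and we write $y=y_e\in T_0\cap\Pi$, $v=v_e$, $d=d(\cdot,y)$. Then $-v$ is admissible on $K_0$ and
\begin{equation}\label{vd}
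\max\{0,\,c_0\,d-2\,\delta_1\}\le v\le C_0\,d\qquad\mbox{on } \cR\cap K_0,
\end{equation}
with $c_0=c(L_0)$ and $C_0$ independent of $\delta_1$. The upper bound holds because $v(y)=0$, $\Phi_0$ is a smooth function of $G$, and $|G(z)-G(y)|+|\langle e,z-y\rangle|\le C\,d(z,y)$ on $K_0$.

Since $\beta<1$, we can choose $0<s_0<s_1<1<s_2$, independent of $\delta_1$, such that
\[
C_0\,s_1\le\frac{s_1^\beta}{2},\qquad s_0^\beta=\frac{s_1^\beta}{4},\qquad s_2^\beta-c_0\,s_2+2\le0.
\]
For $\delta_1\le\lambda\le\varrho/s_2$, we consider
\[
A_\lambda=\{s_0\,\lambda\le d\le s_2\,\lambda\}\subset K_0,\qquad\Psi_\lambda=\lambda^{1-\beta}\,d^\beta-v.
\]
By \eqref{dsub}, $\Psi_\lambda$ is admissible on $A_\lambda$ and $|\xi_{\Psi_\lambda}|\le C\,s_0^{\beta-1}+L_0+C$ there. The set $\cR$ is connected, contains $y$ and is not contained in $\{d\le\varrho\}$. Hence it contains a point where $d=s_1\lambda$. By \eqref{vd}, on $\cR$ we have
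\[
\Psi_\lambda\ge\frac{s_1^\beta}{2}\,\lambda\ \mbox{ if } d=s_1\lambda,\qquad\Psi_\lambda\le\frac{s_1^\beta}{4}\,\lambda\ \mbox{ if } d=s_0\lambda,\qquad\Psi_\lambda\le0\ \mbox{ if } d=s_2\lambda.
\]
Thus \eqref{peak} holds with $\overline y=y$ and with $s_1^\beta\lambda/4$ in place of $\lambda$. In other words, $(A_\lambda,\Psi_\lambda)$ is an $L_1$-peak, with $L_1$ {\it independent of $\lambda$ and $\delta_1$}.

We now fix an integer $J>1/c(L_1)$, set
\[
\lambda_j=\frac{\varrho}{s_2}\left(\frac{s_0}{2\,s_2}\right)^j,\qquad j=1,\dots,J,
\]
and take $\delta_1\le\lambda_J$. The sets $A_{\lambda_1},\dots,A_{\lambda_J}$ are pairwise disjoint. Finally, we choose $\delta$ so small that \eqref{mass} holds for each of these $J$ peaks. The probability measure $\fm_{r,\delta}$ is the same for all of them, therefore
\[
1\ge\sum_{j=1}^J\liminf_{r\to\infty}\fm_{r,\delta}(A_{\lambda_j})\ge J\,c(L_1)>1.
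\]
This contradiction shows that $\cR$ is a point.
\end{proof}

\subsection{Ancient solutions}

\begin{proof}[Proof of Theorem \ref{teo:liouville}]
By \eqref{scaling}, we may assume that $u$ is normalized. In view of Proposition \ref{prop:stat}, it is enough to show that $u$ does not depend on $t$. We fix $h,\varepsilon>0$, and let the constants depend on them. By \eqref{half}, the function $w(t,x)=u(t,x)-u(t-h,x)$ is bounded. It solves
\[
w_t=\dive X,\qquad X_i=g_i(u_{x_i}(t,x))-g_i(u_{x_i}(t-h,x)).
\]
We have $X_i\,w_{x_i}\ge(p_i-1)\,w_{x_i}^2$. Since $|X_i|\le2\,|w_{x_i}|^{p_i-1}$, we also have $X_i\,w_{x_i}\ge c\,|X_i|^{p_i'}$, where $p_i'\ge2$ is the conjugate exponent. We test the equation with $(w-\ell)_+\,\eta^2$, where $\ell\ge0$ and $0\le\eta\le1$ is a cut-off function. By Young's inequality,
\[
2\,|X_i|\,(w-\ell)_+\,\eta\,|\eta_{x_i}|\le\Big(\frac12\,X_i\,w_{x_i}\,\eta^2+C\,|\eta_{x_i}|^{p_i}\Big)\,1_{\{w>\ell\}},
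\]
and so
\[
\sup_t\int(w-\ell)_+^2\,\eta^2\,dx+\iint_{\{w>\ell\}}|\nabla w|^2\,\eta^2\,dt\,dx\le C\iint_{\{w>\ell\}}\Big(|\eta_t|+\sum_i|\eta_{x_i}|^{p_i}\Big)\,dt\,dx.
\]
Recall that $p_i\,(1+\gamma_i)=2$. Then, for $R\ge1$, the function
\[
F(t,x)=\frac1\varepsilon\,w\big(R^2\,t,\,R^{1+\gamma_1}x_1,\dots,R^{1+\gamma_N}x_N\big)-1
\]
satisfies the assumption of Lemma \ref{lm:DG} with $\kappa_i=R^{-\gamma_i}$ and $A$ independent of $R$.

By Lemma \ref{lm:B}, the mean value of $u_t^2$ on any spatial translate of $Q_{2R}$ is at most $C/R^2$. If $R^2\ge h$, the mean value of $w^2$ on any spatial translate of $Q_R$ is then at most $C\,h^2/R^2$. By a covering and Chebyshev's inequality,
\[
|Q_1\cap\{F>0\}|\le\frac{C}{R^2}.
\]
Condition \eqref{H} implies that $\sum_{i=1}^N\gamma_i<2$. Hence, for large $R$, the right-hand side is smaller than $c\prod_i\kappa_i$, and $F\le1/2$ in $Q_{1/2}$. By letting $R\to\infty$ and then $\varepsilon\to0$, we get $w\le0$. The same argument for $-u$ gives $w=0$.
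\end{proof}

\section{Proof of the Main Theorem}\label{sec:5}

We first prove Theorem \ref{teo:holder}, in two parts. Assumption \eqref{H} is in force throughout.
\vskip.2cm\noindent
{\bf Part 1: reduction of the oscillation.} For $\tau\in\R$, we set
\[
f_{i,\tau}(s)=2\,\frac{g_i(\tau+s)-g_i(\tau)}{g_i(\tau+1)-g_i(\tau-1)},\qquad s\in[-1,1].
\]
The denominator is at most $6\,(1+|\tau|)^{p_i-2}$. Hence $|f_{i,\tau}|\le2$ and $f_{i,\tau}'\ge(p_i-1)/3$, so that \eqref{struct} holds with $\nu=\nu(\bp)$. Moreover, $f_{i,\tau}$ depends continuously on $\tau$ in the uniform norm, and $f_{i,\tau}(s)\to s$ uniformly as $|\tau|\to\infty$.

We claim that there exists $R_0=R_0(N,\bp)\ge2$ such that, for every $\tau_1,\dots,\tau_N\in\R$ and every normalized solution $u$ of \eqref{eqf} in $Q_{R_0}$ with $f_i=f_{i,\tau_i}$,
\begin{equation}\label{reduction}
\osc_{Q_1}u_{x_i}\le\frac12,\qquad i=1,\dots,N.
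\end{equation}
If not, there are normalized solutions $u^j$ in $Q_j$, with parameters $\tau_i^j$, which violate \eqref{reduction}. We may assume that $u^j(-1,0)=0$. By \eqref{half}, a subsequence converges to some $u$, uniformly on every $Q_r$. By \eqref{W22}, $D^2u^j$ is bounded in $L^2(Q_r)$ for every $r$. An integration by parts in $x$ then shows that $\nabla u^j\to\nabla u$ in $L^2(Q_r)$ for every $r$.

Up to a further subsequence, each $\tau_i^j$ has a finite or infinite limit. Thus $u$ solves \eqref{eqf} in $(-\infty,0)\times\R^N$, with
\[
f_i(s)=k_i\,|\tau_i+s|^{\widetilde p_i-2}\,(\tau_i+s)+\mathrm{const},\qquad k_i>0,\ \tau_i\in\R.
\]
Here $\widetilde p_i=p_i$ if the limit is finite, while $\widetilde p_i=2$, $k_i=1$, $\tau_i=0$ otherwise. We add $\sum_i\tau_i\,x_i$ to $u$ and replace $x_i$ by $k_i^{1/\widetilde p_i}x_i$. This produces a solution of \eqref{eq} with exponents $\widetilde p_i$ and bounded gradient. These exponents still satisfy \eqref{H}, so Theorem \ref{teo:liouville} shows that $\nabla u$ is a constant $z\in[-1,1]^N$. By Lemma \ref{lm:eps}, for large $j$ we have $|u^j_{x_i}-z_i|\le1/4$ in $Q_1$ for every $i$. This contradiction proves the claim.
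\vskip.2cm\noindent
{\bf Part 2: iteration.} By \eqref{scaling}, it is enough to prove \eqref{holder} for a normalized solution of \eqref{eq} in $Q_1$. For an interval $J=[c-l,c+l]$, we define its intrinsic size
\[
\omega_i(J)=\left(l\ \frac{g_i(c+l)-g_i(c-l)}{2}\right)^\frac12.
\]
This is a continuous function of $J$, with $\omega_i([-1,1])=1$. If $J'\subset J$ has half-length $l'$, then
\begin{equation}\label{omega}
\omega_i(J')^2\le\frac{l'}{l}\,\omega_i(J)^2.
\end{equation}
Set $r_j=(2R_0)^{-j}$. We construct by induction intervals $J_i^j=[c_i^j-l_i^j,c_i^j+l_i^j]\subset[-1,1]$, such that $\omega_i(J_i^j)=2^{-j}$ and
\[
u_{x_i}\in J_i^j\quad\mbox{a.e. in }\ \cQ_j:=(-r_j^2,0)\times\prod_{k=1}^N(-\rho_k^j,\rho_k^j),\qquad\mbox{where }\ \rho_k^j=\frac{2^{-j}\,r_j}{l_k^j}.
\]
For $j=0$, we take $J_i^0=[-1,1]$. Given the intervals at step $j$, the function
\[
U(t,x)=\frac{2^j\,R_0}{r_j}\left[u\Big(\frac{r_j^2\,t}{R_0^2},\frac{\rho_1^j\,x_1}{R_0},\dots,\frac{\rho_N^j\,x_N}{R_0}\Big)-\sum_{i=1}^Nc_i^j\,\frac{\rho_i^j\,x_i}{R_0}\right]
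\]
satisfies $U_{x_i}=(u_{x_i}-c_i^j)/l_i^j$ and
\[
U_t=\sum_i\Big(4^j\,l_i^j\,g_i\big(c_i^j+l_i^j\,U_{x_i}\big)\Big)_{x_i}=\sum_i\big(f_{i,\tau_i}(U_{x_i})\big)_{x_i}\quad\mbox{in } Q_{R_0},\qquad\tau_i=\frac{c_i^j}{l_i^j}.
\]
By \eqref{reduction}, on the cylinder $(-r_j^2/R_0^2,0)\times\prod_k(-\rho_k^j/R_0,\rho_k^j/R_0)$ the derivative $u_{x_i}$ takes values in a subinterval of $J_i^j$ of half-length at most $l_i^j/4$. By \eqref{omega}, its intrinsic size is at most $2^{-j-1}$. We enlarge it inside $J_i^j$ until its size equals $2^{-j-1}$, and we call the result $J_i^{j+1}$. By \eqref{omega} again, $l_i^{j+1}\ge l_i^j/4$. Hence $\rho_i^{j+1}\le\rho_i^j/R_0$, so that $\cQ_{j+1}$ is contained in the cylinder above. This completes the induction.

Since $l_i^j\le1$, the cylinder $\cQ_j$ contains $Q_{(4R_0)^{-j}}$. Since $a_i\ge p_i-1$ on $[-1,1]$, we have $(p_i-1)\,(l_i^j)^2\le4^{-j}$. Therefore
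\[
\osc_{Q_\sigma}u_{x_i}\le C\,\sigma^\alpha\quad\mbox{for } 0<\sigma<1,\qquad\mbox{with }\ \alpha=\frac{\log2}{\log(4R_0)}.
\]
Theorem \ref{teo:holder} is proved.
\vskip.2cm\noindent
{\bf Part 3: conclusion.} Let $u$ be as in the Main Theorem. We use \cite[Theorem 1]{PV}, in the form recorded in \cite[Remark 1.2]{BBLV2}: if $2N/(N+2)<p<2$, every local weak solution of \eqref{eqp} satisfies $\nabla u\in L^\infty_{\rm loc}(I\times\Omega)$. This applies here, because
\[
2-\frac2N\ge\frac{2N}{N+2},\qquad\mbox{for every } N\ge2.
\]
Given a compact subset of $I\times\Omega$, we can then find $M,R>0$ such that Theorem \ref{teo:holder} applies at every point $(t_0,x_0)$ of one of its neighborhoods. By \eqref{holder}, $\nabla u$ has a representative which satisfies
\[
|\nabla u(t,x)-\nabla u(t',x')|\le C\,\Big(|t-t'|^\frac12+|x-x'|\Big)^\alpha
\]
on that compact set, with $\alpha=\alpha(N,p)$ and $C=C(N,p,M,R)$. \qed

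\end{document}
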